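\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[english]{babel}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\fp}{\mathop{\rm f.p.}}
\newcommand{\nn}{{\bf n}}
\newcommand{\dm}{d_{\min}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title{\textbf{Singular limits of nonlinear wave equations beyond a collision of vortices}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the limit $\eps\to0^+$ of the equation $\Box u+(|u|^2-1)u/\eps^2=0$ in $\R^{1+2}$, with $u$ complex valued, when two vortices of degree one meet. For well-prepared data and any sufficiently small speed independent of $\eps$, we compute the motion of the vortices after the collision. The limit is not determined by its past: every outgoing direction occurs. In general it is not a minimal submanifold either, even in the sense of rectifiable varifolds: a positive fraction of the energy leaves along the light cone, and the vortices emerge with a smaller speed, given by an explicit system of two ordinary differential equations. The same holds for parallel vortex strings. The proof rests on a derivation of the relativistic law of motion of the vortices, including the reaction of their own radiation, with an error which is a power of $\eps$.
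\end{abstract}

\section{Introduction}

The subject of this paper is the hyperbolic Ginzburg--Landau equation
\begin{equation}\label{eqhyp}
\Box u+\frac1{\eps^2}(|u|^2-1)u=0
\end{equation}
for
$$
u:\R\times\R^n\to\C,\qquad n\ge2,
$$
where $\Box=\partial_t^2-\Delta$ and $\eps>0$ is small. Its topological defects are vortices if $n=2$ and strings if $n=3$. With $\Lambda:=|\log\eps|$ and $W(u):=\frac14(1-|u|^2)^2$, the rescaled lagrangian, stress-energy tensor and energy density are
\begin{gather*}
\ell_\eps:=\frac1\Lambda\Big(\frac{|\nabla u|^2-|u_t|^2}2+\frac{W(u)}{\eps^2}\Big),\\
T_\eps^{\alpha\beta}:=\frac1\Lambda(\partial^\alpha u,\partial^\beta u)-\ell_\eps\,\eta^{\alpha\beta},
\qquad e_\eps:=T^{00}_\eps .
\end{gather*}
As $\eps\to0^+$ they are expected to concentrate on a time-like minimal submanifold of codimension two.

Bellettini, Novaga and Orlandi \cite{BNO} proved that the limit $\ell$ of $\ell_\eps$ defines a stationary rectifiable lorentzian varifold, singularities included, provided the limit measures satisfy three conditions. The first one, (A1), asks that the limit energy $e$ be absolutely continuous with respect to $\ell$; weaker notions of varifold are developed in \cite{BNO2}. For $n\ge3$ and well-prepared data, Jerrard \cite{Je11} proved the convergence without such conditions, as long as the minimal submanifold is smooth and embedded, and remarked that this is unlikely to persist for all times. See \cite{CJ}, \cite{DJM} for gauged and scalar models. For $n=2$, the motion of vortices with speeds of order $\Lambda^{-1/2}$ was derived up to the first collision in \cite{Je99}, \cite{Lin}. At speeds of order one, Neu \cite{Neu} argued formally that vortices behave as the point charges of planar electrodynamics. The corresponding theory for strings, with a logarithmically renormalized self-force, is found in \cite{KR}, \cite{LR}, \cite{DQ}.

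These works leave open what happens to well-prepared solutions after a singularity: whether the limit is still minimal, and whether it is determined by the initial position and velocity of the defects. We show that both answers are negative, and we find the law that holds instead.

Let $n=2$. Time-like minimal submanifolds are then straight lines, and a singularity is a point where two of them meet. We consider two vortices of degree one which arrive at the origin with momenta $\pm(p,0)$ per unit mass, hence with Lorentz factor $\gamma_0=\sqrt{1+p^2}$; here $p$ is small and independent of $\eps$. Our main result (Theorem \ref{teomain}) states that, in the limit, they leave in opposite directions, deflected by some angle $\chi$, and that every angle is obtained for a suitable impact parameter $b_\eps\to0$. The outgoing Lorentz factor $\gamma$ is a function of $\chi$, determined by the system \eqref{ode}, and
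\begin{equation}\label{loss}
\gamma_0-\gamma=\frac{p^6}6\,\sin^2\chi\;\big(1+O(p^2)\big).
\end{equation}
The missing energy $2\pi(\gamma_0-\gamma)$ is carried by the light cone, where $\ell=0$. Thus, unless $\sin\chi=0$, both (A1) and the conclusion of \cite{BNO} fail.

The mechanism is the following. The energy of a vortex is evenly distributed, on a logarithmic scale, over all distances between $\eps$ and $1$. The two vortices repel each other and turn around at a distance which is a fixed power of $\eps$. At all larger distances the turn is seen as instantaneous and produces radiation, and these distances are a positive fraction of the logarithmic range.

In the first part of the paper we study the law of motion of point vortices, which is a delay equation, and we compute its limit (Proposition \ref{proscat}). In the variable $\log\log(d/\eps)$, where $2d$ is the distance between the vortices, the velocities follow a gradient flow in the hyperbolic plane.

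In the second part we show that solutions of \eqref{eqhyp} follow the point vortices (Proposition \ref{prostab}). Since errors may be amplified by a power of $1/\eps$ during the collision, the comparison has to be accurate up to a power of $\eps$, and the self-force has to be retained exactly. We use a weighted energy in comoving coordinates, as in \cite{Je11}, a modulated stress-energy tensor, as in \cite{Se}, and lower bounds with polynomial errors, in the spirit of \cite{JS}.

We end with some comments on higher dimensions and on the limits of the method.

\subsection{Notation}

Points of $\R^{1+2}$ are written $x=(t,\hat x)$, and $\bar x:=(t,-\hat x)$. The Minkowski metric is $\eta={\rm diag}(-1,1,1)$, with scalar product $\langle\cdot,\cdot\rangle$, and
$$
\HH:=\{P:\ \langle P,P\rangle=-1,\ P^0>0\}
$$
is the hyperbolic plane. The real scalar product in $\C$ is $(\cdot,\cdot)$. We set $j=j(u):=(iu,\dd u)$ and $\omega:=\dd j$. For a solution of \eqref{eqhyp}, both $j$ and $T_\eps$ are divergence free. For $y\in\R^2$, $(r,\theta)$ are polar coordinates, $\theta_h(y):=\theta(y-h)$ and $y^\perp:=(-y_2,y_1)$.

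The constants $c,C>0$ do not depend on $\eps$, $p$ or the impact parameter. The parameter $\eps$ is always small, depending on $p$. A quantity is \emph{negligible} if it is $O(\eps^c)$.

For a map $v$ of two variables let $g(v):=\frac12|\nabla v|^2+W(v)/\eps^2$. Let $f(r/\eps)e^{i\theta}$ be the radial vortex; recall that $1-f=O(r^{-2})$ and $f'=O(r^{-3})$. Its energy in the disc $B_s$ is $\pi\log(s/\eps_*)+O(\eps^2/s^2)$, which defines a fixed multiple $\eps_*$ of $\eps$. Moreover
\begin{equation}\label{bbh}
\int_{B_s}g(v)\ge\pi\log\frac s{\eps_*}\qquad\text{if } v=e^{i\theta}\text{ on }\partial B_s .
\end{equation}
Indeed the minimal energy minus $\pi\log s$ is nonincreasing in $s$ \cite[Lemma III.1]{BBH}, and the radial vortex is a local minimizer \cite{Mi}.

\section{Point vortices}\label{secpoint}

\subsection{The retarded field}

Let $z(\tau)$ be a smooth time-like curve, parametrized by proper time and straight in the distant past, and let $P:=\dot z\in\HH$, $a:=\ddot z$. For $x$ off the curve set $\Delta:=x-z(\tau')$, $s:=\sqrt{-\langle\Delta,\Delta\rangle}$ and
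\begin{equation}\label{field}
F_{\alpha\beta}(x):=\fp\int\frac{\Delta_\alpha P_\beta(\tau')-\Delta_\beta P_\alpha(\tau')}{s^3}\,\dd\tau' .
\end{equation}
The integral is over the part of the curve in the past of $x$. The Hadamard finite part is computed by one integration by parts, discarding the boundary term at $s=0$. This is the differential of the potential $\int P s^{-1}\dd\tau'$ (defined up to a divergent constant), and $1/(2\pi s)$ is the forward fundamental solution of $\Box$. Hence $F$ is the retarded Maxwell field of a point charge $2\pi$.

An observer with velocity $U\in\HH$ sees the electric field $E_\alpha(x,U):=F_{\alpha\beta}(x)U^\beta$. If charge and observer are at rest, $E$ is the Coulomb field $\hat x/|\hat x|^2$. Off the curve, the dual of $F$ is closed, divergence free, and has period $2\pi$. We write it as $\dd\varphi$. Then $\Box\varphi=0$, the map $e^{i\varphi}$ is single valued, and in any positive orthonormal frame $(U,e_1,e_2)$
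\begin{equation}\label{dual}
(\partial_{e_1}\varphi,\partial_{e_2}\varphi)=E^\perp,\qquad |\partial_U\varphi|=|F_{12}| .
\end{equation}

We shall need the contribution to \eqref{field} of a straight line through the origin with direction $P$. If $\delta>0$ is the hyperbolic distance of $U$ from $P$, then
\begin{equation}\label{lines}
\tau E(\tau U,U)=
\begin{cases}
\nabla_U\delta/\sinh\delta&\text{for the whole line, }\tau\ne0,\\
-\nabla_U\log(1+\cosh\delta)&\text{for the past half-line, }\tau>0,\\
\nabla_U\log\sinh\delta&\text{for the future half-line, }\tau>0 .
\end{cases}
\end{equation}
The first formula is Coulomb's law. In the second case the numerator is $\tau(P-U\cosh\delta)=-\tau\sinh\delta\,\nabla_U\delta$, and
$\int_0^\infty(1+2\sigma\cosh\delta+\sigma^2)^{-3/2}\dd\sigma=(1+\cosh\delta)^{-1}$.
The third formula is the difference of the first two.

\subsection{The law of motion}

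We consider two vortices, moving on a curve $z$ and on its image $\bar z$, and we set $d(\tau):=|\hat z(\tau)|$. Let $\bar E(\tau)$ be the electric field of $\bar z$ at $(z(\tau),P(\tau))$. The field of $z$ itself at this point is formally $\int_0^\infty I(\tau,\sigma)\,\dd\sigma$, where $\sigma=\tau-\tau'$ is the lag. Writing
$$
P':=P(\tau-\sigma),\qquad A:=\int_0^1\xi\,a(\tau-\xi\sigma)\,\dd\xi,
$$
we have $\Delta=\sigma P'+\sigma^2A$, so that
\begin{equation}\label{kernel}
I(\tau,\sigma)=\frac1\sigma\,
\frac{A\langle P',P\rangle-P'\langle A,P\rangle}{|\langle P'+\sigma A,P'+\sigma A\rangle|^{3/2}} .
\end{equation}
This behaves like $-a/(2\sigma)$ as $\sigma\to0$. We cut it off at $\rho:=\eps^\nu$, where $\nu>0$ is a small absolute constant. Let $Q:=(\gamma_0,p,0)\in\HH$, let $|b|\le p$, and let $\Theta$ be smooth, equal to $0$ for $\tau\le-3$ and to $1$ for $\tau\ge-2$. The law of motion with impact parameter $b$ is
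\begin{equation}\label{law}
\begin{aligned}
&\frac a2\,\log\frac{2\rho}{{\rm e}\,\eps_*}
=\Theta(\tau)\Big(\bar E+\int_\rho^\infty I\,\dd\sigma\Big),\\
&z(\tau)=\tau Q+(0,0,b)\quad\text{for }\tau\le-3 .
\end{aligned}
\end{equation}
The constant in the logarithm is dictated by Lemma \ref{lemnear}.

\begin{Proposition}\label{probounds}
Let $\nu$ be small, and let $p>0$ be small depending on $\nu$. Then \eqref{law} has a smooth solution on $(-\infty,2]$, which depends continuously on $b$. On $[-3,2]$ it satisfies
\begin{equation}\label{bounds}
|\hat P|\le Cp,\qquad \eps^{Cp^2}\le d\le1,\qquad
|a^{(i)}|\le\frac C{\Lambda d^{\,i+1}}\quad(0\le i\le8).
\end{equation}
With $\dm:=\min_{[-2,2]}d$ and $\cF:=d\,(\bar E+\int_d^\infty I\,\dd\sigma)$, on $[-2,2]$ we have
\begin{gather}
d\log(d/\eps)\,a=2\cF+O(1/\Lambda),\label{newton}\\
\dot d^{\,2}\ge\frac1\Lambda\log\frac d\dm,\qquad
\int_{-2}^2\frac{\dd\tau}d\le4\sqrt{\Lambda|\log\dm|}\le Cp\Lambda .\label{total}
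\end{gather}
\end{Proposition}

\begin{proof}
Let $m$ be the supremum of $d^{\,i+1}|a^{(i)}|$, $0\le i\le8$, up to the current time. Suppose that
\begin{equation}\label{boot1}
d\ge\sqrt\rho,\qquad |\hat P|\le p_1,\qquad m\le1,
\end{equation}
where $p_1\le1/100$ is an absolute constant chosen below. The right hand side of \eqref{law} then involves only $z(\tau)$, $P(\tau)$ and the curve before $\tau-\rho$. So \eqref{law} is solved in steps as an ordinary differential equation, with a smooth solution continuous in $b$. It suffices to improve \eqref{boot1}.

Fix $\tau$ and choose the unit of length so that $d(\tau)=1$. Then $\frac12\le d\le2$ on $[\tau-10,\tau]$. We split the integrals smoothly into lags $\sigma\le10$ and $\sigma\ge5$.

For $\sigma\le10$, \eqref{kernel} shows that $\sigma I$ and its first eight $\tau$-derivatives are $O(m)$, and that
\begin{equation}\label{Iexp}
I=-\frac a{2\sigma}+O(m).
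\end{equation}
The past light cone of $z(\tau)$ meets $\bar z$ transversally, at a lag between $1$ and $3$. After integrating by parts and taking $s$ as variable, the corresponding part of $\bar E$ is the integral of a smooth function of $z,P$ at $\tau$ and of $z,P,a$ at $\tau'$. It is therefore bounded together with eight derivatives.

For $\sigma\ge5$ we have $s\ge c\sigma$ on both curves. Keeping $\tau'$ as variable, the integrands and their $\tau$-derivatives are $O(\sigma^{-2})$.

Altogether $m\le C(1+m|\log\rho|)/\Lambda=C/\Lambda+C\nu m$, hence $m\le C/\Lambda$ for small $\nu$. Now \eqref{newton} follows from \eqref{law} and \eqref{Iexp}.

The same description shows that $\cF$ differs by $O(p_1+m)$ from its value $(0,\hat z/2d)$ for two vortices at rest. If $p_1$ is small, \eqref{newton} gives for $\tau\ge-2$
$$
\ddot d\ge\frac{\hat z\cdot\hat a}d\ge\frac1{2\Lambda d}.
$$
Thus $d$ is convex, and the first inequality in \eqref{total} holds, with $\dm$ the minimum up to the current time. At $\tau=-2$ we have $d\ge p$ and $|\dot d|\le2p$, so that $|\log\dm|\le Cp^2\Lambda$. Integrating $\dd\tau/d=|\dd\log d|/|\dot d|$ on the two monotone branches of $d$ gives the rest of \eqref{total}. Finally $|\hat P|\le p+\int|a|\le Cp$. For small $p$ this improves \eqref{boot1}.
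\end{proof}

\subsection{Scattering}

Let
$$
\cD(\kappa,\gamma,\chi):=(\gamma+\kappa)^2+(\gamma^2-1)(\kappa^2-1)\sin^2\chi,
$$
and consider for $1\le\kappa\le\gamma_0$ the system
\begin{equation}\label{ode}
\begin{aligned}
\frac{\dd\gamma}{\dd\kappa}&=\kappa\Big(2\gamma-\frac1\gamma-2(\gamma^2-1)\frac{\partial_\gamma\cD}{\cD}\Big),\\
\frac{\dd\chi}{\dd\kappa}&=-\frac{2\kappa(\kappa^2-1)\sin2\chi}{\cD}.
\end{aligned}
\end{equation}

\begin{Definition}
The scattering curve $\cS_p\subset\HH$ consists of the values at $\kappa=\gamma_0$ of
$$
\big(\gamma,\sqrt{\gamma^2-1}\cos\chi,\sqrt{\gamma^2-1}\sin\chi\big),
$$
where $(\gamma,\chi)$ solves \eqref{ode} with $\gamma(1)=1$ and $\chi(1)$ arbitrary.
\end{Definition}

For small $p$ the map $\chi(1)\mapsto\chi(\gamma_0)$ is $C^1$-close to the identity of the circle, so $\cS_p$ has exactly one point for each angle. Evaluating the first equation at $\gamma=\kappa$ we find
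$$
\frac{\dd(\kappa-\gamma)}{\dd\kappa}
=\frac{2(\kappa^2+1)(\kappa^2-1)^2\sin^2\chi}{\cD(\kappa,\kappa,\chi)}+O(|\kappa-\gamma|).
$$
By the second equation $\sin\chi$ varies by a factor $1+O(p^2)$. Hence \eqref{loss} holds on $\cS_p$. In particular $Q,\bar Q\in\cS_p$, and all the other points have $1<\gamma<\gamma_0$.

\begin{Proposition}\label{proscat}
Let $p$ be small.
\begin{itemize}
\item[(i)] If $b=b_\eps\to0$, then along a subsequence $z(\tau)$ converges uniformly to $\tau Q$ for $\tau\le0$ and to $\tau P_+$ for $0\le\tau\le2$, where $P_+\in\cS_p$.
\item[(ii)] Every $P_+\in\cS_p\setminus\{Q\}$ is obtained for a suitable choice of $b_\eps\to0$.
\end{itemize}
If $P_+\ne Q$, then $\dm=\eps^{1-\exp(-p^2/2)+o(1)}$.
\end{Proposition}

\begin{proof}
Consider any sequence with $|b_\eps|\le p$. Set
$$
\lambda:=\log\frac{\log(d/\eps)}\Lambda\le0,
$$
let $\lambda_\eps$ be its value at $\dm$, and assume $\lambda_\eps\to\lambda_0$. If $\lambda_0=0$, then $\int|a|\to0$ by \eqref{bounds} and \eqref{total}, so $P\to Q$ uniformly.

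Suppose $\lambda_0<0$. On the two monotone branches of $d$ we regard $P$ as a function $P^-_\eps(\lambda)$, respectively $P^+_\eps(\lambda)$. By \eqref{newton} and \eqref{total},
\begin{equation}\label{flow}
\frac{\dd P^\pm_\eps}{\dd\lambda}=\frac{2\cF+o(1)}{\dot d}=O\big((\lambda-\lambda_\eps)^{-1/2}\big).
\end{equation}
For fixed $\delta>0$, \eqref{total} bounds the time spent in $\{d\le\delta\}$ by a multiple of $\delta$, while $a\to0$ in $\{d\ge\delta\}$. Therefore $b_\eps\to0$, the time $t_\eps$ of closest approach tends to $0$, and both branches extend up to $\lambda=o(1)$. By \eqref{flow}, along a subsequence $P^\pm_\eps$ converge uniformly to continuous maps $P^\pm:[\lambda_0,0]\to\HH$ with
$$
P^-(0)=Q,\qquad P^-(\lambda_0)=P^+(\lambda_0).
$$
Moreover $z$ converges as in (i), with $P_+:=P^+(0)$.

Fix $\lambda\in(\lambda_0,0)$ and dilate the curve about $(t_\eps,0)$ so that the corresponding value of $d$ becomes $1$. By \eqref{total}, the dilated curve still spends a time $O(\delta)$ in $\{d\le\delta\}$. In $\{\delta\le d\le1/\delta\}$ we have $a\to0$ and $P\to P^\pm(\lambda)$. So the curve converges, smoothly away from the origin, to the broken line with directions $P^-(\lambda)$, $P^+(\lambda)$, and $\dot d\to\pm|\hat P^\pm(\lambda)|\ne0$.

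The past light cones of the two points with $d=1$ do not pass through the origin, and the integrands are $O(\sigma^{-2})$ for large lags. Hence the scale invariant quantity $\cF$ converges to its value for the two broken lines. At a point $\tau P^\pm$ we have $d/\dot d=\tau$, so the right hand side of \eqref{flow} tends to $2\tau E$. Here the half-line through the point itself gives no contribution, by \eqref{kernel}, and the others are given by \eqref{lines}. We can pass to the limit in \eqref{flow} by dominated convergence.

A point of the incoming branch sees only the line with direction $\bar P^-$. Thus $\hat P^-$ keeps its direction, and its rapidity $q$ satisfies $\dd q/\dd\lambda=2/\sinh2q$. For $\kappa:=\cosh q$ this means
\begin{equation}\label{incoming}
\kappa^2=\gamma_0^2+2\lambda .
\end{equation}
A point of the outgoing branch sees the future half-line $\bar P^+$ and the past half-lines $P^-$, $\bar P^-$. Let $\gamma=\cosh q_+$ and $\chi$ be the Lorentz factor and the angle of $P^+$. Its distances $\delta_1,\delta_2$ from $P^-,\bar P^-$ satisfy
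$$
(1+\cosh\delta_1)(1+\cosh\delta_2)=(1+\gamma\kappa)^2-(\gamma^2-1)(\kappa^2-1)\cos^2\chi=\cD .
$$
Consequently
$$
\frac{\dd P^+}{\dd\lambda}=\nabla_{P^+}\big(\log\sinh2q_+-2\log\cD\big).
$$
Since the metric of $\HH$ is $\dd q_+^2+\sinh^2q_+\,\dd\chi^2$ and $\dd\lambda=\kappa\,\dd\kappa$, this is \eqref{ode}.

If $\kappa(\lambda_0)>1$, then $(\gamma,\chi)=(\kappa,0)$ at $\lambda_0$. By uniqueness this holds for all $\lambda$, and $P_+=Q$. If $\kappa(\lambda_0)=1$, then $\gamma(\lambda_0)=1$, and $\chi$ has a limit at $\lambda_0$ because its derivative is bounded. Hence $P_+\in\cS_p$, and $\lambda_0=-p^2/2$ by \eqref{incoming}. This proves (i) and the formula for $\dm$.

We have also shown that all limit points of $P(2)$ lie in $\cS_p$. So for small $\eps$ the direction of $\hat P(2)$ is well defined and continuous in $b\in[-p,p]$. For $b=p$ it tends to $(1,0)$. For $b=0$ the point $\hat z$ remains on the negative $x^1$-axis, and the direction is $(-1,0)$. By continuity and by the symmetry $b\mapsto-b$, for any given angle $\chi\ne0$ there is $b_\eps$ such that $\hat P(2)$ has angle $\chi$. Then $\lambda_0<0$ along every subsequence, so $b_\eps\to0$, and $P_+$ is the point of $\cS_p$ with angle $\chi$.
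\end{proof}

\subsection{The field near a vortex}

From now on $\varphi$ denotes the sum of the phases generated by $z$ and $\bar z$. For $|t|\le7/4$, at distance at least $\delta\in(0,1]$ from the two curves, \eqref{field} and \eqref{bounds} give the crude bound
\begin{equation}\label{crude}
|\partial\varphi|+|\partial^2\varphi|\le\frac{C(\delta\,\dm)^{-C}}{1+|\hat x|},
\end{equation}
with an exponent independent of $\nu$. For large $|\hat x|$ only the uniform motion before $\tau=-3$ contributes.

Near $z$ we use Fermi coordinates $x=z(\tau)+y_1e_1(\tau)+y_2e_2(\tau)$, $r=|y|\le d/4$. Here $(P,e_1,e_2)$ is a positive orthonormal frame with $\dot e_i=a_iP$, and $a_i:=\langle a,e_i\rangle$. The metric becomes
$$
-N^2\dd\tau^2+|\dd y|^2,\qquad N:=1+a\cdot y .
$$
In these coordinates $a$ and $\dot a$ stand for $(a_1,a_2)$ and its derivative, and $\nabla$ is the gradient in $y$. The same notation is used near $\bar z$. We set
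$$
G:=\log r+\frac{a\cdot y}2\,\log\frac r{\eps_*}.
$$

\begin{Lemma}\label{lemnear}
For $|\tau|\le2$ and $r\le d/4$,
\begin{equation}\label{near}
|N\nabla\varphi-\nabla^\perp G|\le C\,\frac{r+\rho}{d^2},\qquad|\partial_\tau\varphi|\le\frac Cd .
\end{equation}
In particular $\psi:=\varphi-\theta$ satisfies $|\partial\psi|\le Cd^{-1}(1+|\log r|/\Lambda)$.
\end{Lemma}

\begin{proof}
Choose units so that $d(\tau)=1$, and let $m=C/\Lambda$. The field of $\bar z$ is smooth and bounded in the tube, and its electric part is $\bar E+O(r)$.

For the field of $z$ we have $\Delta=y+\Delta_0$, where $\Delta_0=z(\tau)-z(\tau-\sigma)$. Since $\langle y,P\rangle=0$, we can write $s^2+r^2=\sigma^2H(\sigma,y)$, with $H(0,y)=N$ and $H-1=O(m)$ in $C^6$ for $\sigma\le2$. So $\xi:=\sigma\sqrt H$ is an admissible variable. The part $\xi\ge1$ of the integral is Lipschitz in $y$. The part $\xi\le1$ of $E(x,P(\tau))$ is
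$$
\fp\int_r^1\frac{M(\xi,y)}{(\xi^2-r^2)^{3/2}}\,\dd\xi,\qquad
M:=\big(\Delta\langle P',P\rangle-P'\langle\Delta,P\rangle\big)\frac{\dd\sigma}{\dd\xi}.
$$
By Taylor's formula $M=M_0+M_1\xi+M_2\xi^2+M_3(\xi,y)\xi^3$, where
$$
M_0=-\frac y{\sqrt N},\qquad M_1=O(mr),\qquad M_2=-\frac a2+O(mr),
$$
and $M_3$ is bounded in $C^2$. The finite parts corresponding to $1,\xi,\xi^2$ are
$$
-\frac1{r^2}+O(1),\qquad O(1),\qquad\log\frac2r-1+O(r^2).
$$
After integrating by parts and taking $s$ as variable, the last term is seen to be Lipschitz in $y$, with value $\int_0^1M_3(\xi,0)\,\dd\xi$ at $y=0$. For $y=0$ we have $M\xi^{-3}\dd\xi=I\,\dd\sigma$ and $\xi/\sigma\to1$. Adding up, and using \eqref{Iexp} for $\sigma\le\rho$, the total field is
$$
E=\frac y{r^2\sqrt N}+\frac a2\log\frac{{\rm e}\,r}{2\rho}+\int_\rho^\infty I\,\dd\sigma+\bar E+O(r+\rho+mr|\log r|).
$$
By \eqref{law}, the second, third and fourth terms add up to $\frac a2\log(r/\eps_*)$. Since $mr|\log r|\le C(r+\eps)$, we obtain
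$$
NE=\frac y{r^2}+\frac{(a\cdot y)\,y}{2r^2}+\frac a2\log\frac r{\eps_*}+O(r+\rho)=\nabla G+O(r+\rho).
$$
For $F_{12}$ the same computation applies with $M_0=0$ and $M_1,M_2=O(mr)$, so $F_{12}$ is bounded. We conclude by \eqref{dual}.
\end{proof}

\section{Convergence as $\eps\to0^+$}\label{secconv}

\subsection{Assumptions on the initial data}

Let $R:=d/8$. Fix a smooth nonincreasing function $\zeta_0$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$, and set $\zeta:=\zeta_0(r/R)$. We use the time function
$$
\vartheta:=t+\zeta_0(r/2R)\,(z^0(\tau)-t)
$$
in the two tubes, and $\vartheta:=t$ elsewhere. By \eqref{bounds}, $|\dd\vartheta-\dd t|\le Cp$ and $|\partial^2\vartheta|\le C/d$. Its level sets $\Sigma_\vartheta$, $|\vartheta|\le3/2$, are thus uniformly space-like graphs, with future unit normal $\nn$. For $r\le R$ they are the flat discs $\{\tau={\rm const}\}$, and there $\nn=N^{-1}\partial_\tau$. On $\Sigma_\vartheta$, the symbol $d$ refers to this value of $\tau$.

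Let $u_*:=\big(1-\zeta+\zeta f(r/\eps)\big)e^{i\varphi}$ in the tubes, and $u_*:=e^{i\varphi}$ elsewhere.

\begin{Definition}\label{defprep}
Smooth solutions $u_\eps$ of \eqref{eqhyp} are well prepared, with impact parameters $b_\eps$, if on $\Sigma_{-3/2}$ their Cauchy data differ from those of $u_*$ by at most $\eps^2$ in $H^1\times L^2$, and their derivatives up to order two are bounded by a fixed power of $1/\eps$.
\end{Definition}

Such data are obtained by mollifying those of $u_*$ near the two zeros, at the scale of a high power of $\eps$. They generate global smooth solutions, the equation being energy subcritical. The total degree is two, so the energy is only locally finite; see Remark \ref{remdim} for finite energy solutions.

We note that
\begin{equation}\label{holder}
\|u_\eps\|_{C^{0,1/2}(\{|\vartheta|\le3/2\})}\ \text{ is bounded by a power of }1/\eps .
\end{equation}
Indeed, by finite speed of propagation the energy is polynomially bounded on sets of bounded diameter. In the local energy estimate for $\partial u$, the source is controlled by
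$\eps^{-2}(1+\|u\|_{L^{16}}^2)\|\partial u\|_{L^{8/3}}$, which is sublinear in $\|\partial u\|_{H^1}$. So the second derivatives are polynomially bounded in $L^2$ on each slice, uniformly locally. Hence so is $u$ in $W^{1,6}$ of space-time, and \eqref{holder} follows.

\subsection{A static estimate}

For a smooth map $v:B_R\to\C$, with $j=j(v)$ and $\omega={\rm curl}\,j$, we set
\begin{gather*}
g_h:=\frac12|\nabla v-iv\nabla\theta_h|^2+\frac{W(v)}{\eps^2},\\
\hat g:=g(v)-j\cdot\nabla\theta+\frac1{2r^2}=g_0+\frac{1-|v|^2}{2r^2}.
\end{gather*}
We write $\int^{\rm ren}$ for the limit, as $\delta\to0$, of the integral over $\{r>\delta\}$ minus $\pi\log(1/\delta)$. Define
\begin{align*}
S_0&:=\int^{\rm ren}\zeta\,(\hat g-\omega\log r)-\pi\log\frac1{\eps_*},\\
S_1&:=\int\zeta\,y\,\Big(\hat g-\frac\omega2\log\frac r{\eps_*}\Big),\\
S_2&:=\frac1{R^2}\int_{B_R}r^2g_0 .
\end{align*}
Roughly, $S_0$ is the excess energy and $S_2$ measures the displacement of the vortex. The next lemma says that $S_1$, although it is a first moment, is also of second order. This is where the exact value of $\eps_*$ is needed.

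\begin{Lemma}\label{lemstatic}
Let $\sqrt\eps\le R\le1$, $\int_{B_R}g(v)\le4\log(R/\eps)$ and $S_2\le\Lambda^{-1}$. Then
\begin{gather}
|S_0|+\frac{|S_1|}R\le C\,(S_0+CS_2+\eps^c),\label{static}\\
\int_{B_R}g(v)=\pi\log\frac R\eps+S_0+O(1).\label{staticbis}
\end{gather}
\end{Lemma}

\begin{proof}
We rescale to $R=1$. This changes $S_0$ by $(\int\zeta\omega-2\pi)\log R$, which is negligible by \eqref{jac} below.

{\it Step 1: location of the vortex.}
By \cite[Theorems 4.1 and 6.1]{SS} there are disjoint closed discs, with centres $h_i$ and radii adding up to $\eps^{1/4}$, which cover $\{||v|-1|\ge\frac12\}\cap B_{1-\eps}$ and have the following property. Let $n_i$ be the degree of $v$ on the boundary of the $i$-th disc, or $0$ if the disc is not contained in $B_{1-\eps}$. Then
\begin{gather*}
\int g(v)\ge\pi\Big(\frac34\Lambda-C\Big)\sum|n_i|,\\
\Big|\int\phi\,\omega-2\pi\sum n_i\phi(h_i)\Big|\le C\eps^{1/4}\Lambda\,{\rm Lip}\,\phi
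\end{gather*}
for all $\phi$ vanishing on $\partial B_1$. Since $4<3\pi/2$, we have $\sum|n_i|\le1$. An integration by parts gives $\int\zeta_0(4r)\,\omega=2\pi+O(\sqrt{S_2})$. So exactly one degree is nonzero, it equals $1$, and the centre $h$ of that disc satisfies $|h|\le1/4$. With $\tilde\jmath:=j-\nabla\theta_h$,
\begin{equation}\label{jac}
\Big|\int\nabla^\perp\phi\cdot\tilde\jmath\,\Big|
=\Big|\int\phi\,\omega-2\pi\phi(h)\Big|\le C\eps^{1/4}\Lambda\,{\rm Lip}\,\phi .
\end{equation}
Outside $B_{\eps^{1/8}}(h)$ we shall use the identity
\begin{equation}\label{split}
g(v)=g_h+\tilde\jmath\cdot\nabla\theta_h+\frac12|\nabla\theta_h|^2+\frac12(1-|v|^2)|\nabla\theta_h|^2 .
\end{equation}
In this region the last term is negligible in $L^1$, and $|\tilde\jmath|\le\sqrt{2g_h}$ up to a term which is $O(\eps\Lambda)$ in $L^1$.

{\it Step 2: the core.}
Let $s:=\eps^{1/16}$, and for $s^2\le\xi\le s$ set
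$$
Y(\xi):=\int_{B_\xi(h)}g(v)-\pi\log\frac\xi{\eps_*},\qquad
Z(\xi):=\int_{B_1\setminus B_\xi(h)}\zeta g_h .
$$
By \eqref{split} and \eqref{jac}, applied to a truncation of $\log|y-h|$, the sum $Y+Z$ is constant up to a negligible error.

For $\xi$ outside a set of measure $2\eps^{1/4}$, the circle $\partial B_\xi(h)$ avoids the discs of Step 1. On it $v=|v|e^{i(\theta_h+\phi)}$, with $||v|-1|\le\frac12$ and $\phi$ single valued. Extend $v$ to $B_{2\xi}(h)$ by interpolating linearly between $|v|$ and $1$, and between $\phi$ and its mean. The term linear in $\phi$ integrates to zero on each circle, so the extension has energy at most
$$
\pi\log2+C\xi\int_{\partial B_\xi(h)}g_h+C\frac{\eps^2}{\xi^2}.
$$
By \eqref{bbh} we get $-Y(\xi)\le-C\xi Z'(\xi)+\eps^c$. Therefore, for a smaller $c$, the nonincreasing function $V(\xi):=Z(\xi)-Z(s)-Y(s)-\eps^c$ satisfies $V\le-C\xi V'$ for these $\xi$. Since $V(s^2)\le C\Lambda$, integration from $s^2$ to $s$ gives $V(s)\le C\Lambda s^{1/C}$. Writing from now on $Y=Y(s)$ and $Z=Z(s)$, we have proved
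\begin{equation}\label{core}
Y\ge-\eps^c .
\end{equation}
If $|h|\ge2s$, then \eqref{core} implies $\int_{B_s(h)}g_0\ge c\Lambda$. So in all cases
\begin{equation}\label{hbound}
\Lambda|h|^2\le CS_2+\eps^c .
\end{equation}

{\it Step 3: the term $S_0$.}
Integrating by parts,
\begin{equation}\label{S0parts}
S_0=\int\zeta g(v)+\int\log r\,\nabla^\perp\zeta\cdot j+\int^{\rm ren}\frac\zeta{2r^2}-\pi\log\frac1{\eps_*},
\end{equation}
which gives \eqref{staticbis}. Inserting \eqref{split} outside $B_s(h)$, we find
$$
S_0=Y+Z+\int_{B_1\setminus B_s(h)}\big(\zeta\nabla\theta_h+\log r\,\nabla^\perp\zeta\big)\cdot\tilde\jmath+\Phi(h)+O(\eps^c).
$$
Here $\Phi$ is a smooth radial function, independent of $v$ and $\eps$. Its value at $0$ is $(-\pi+2\pi-\pi)\int\zeta_0'\log r\,\dd r=0$, so $\Phi(h)=O(|h|^2)$. The vector field in the integral differs from $\nabla^\perp(\zeta\log\max\{|y-h|,s\})$ by a term of size $O(|h|)$ supported in $\{r\ge\frac12\}$. On that set $\int|\tilde\jmath|\le C(\sqrt{S_2}+|h|)$. By \eqref{jac} and \eqref{hbound},
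\begin{equation}\label{S0}
S_0=Y+Z+O(S_2+\eps^c).
\end{equation}

{\it Step 4: the term $S_1$.}
All the identities in this step hold up to negligible errors. Replacing $r$ by $\max\{r,\eps\}$ and using \eqref{jac},
$$
\int\zeta\,y\,\frac\omega2\log\frac r{\eps_*}=\pi h\log\frac{|h|}{\eps_*}.
$$
In the core,
$$
\int_{B_s(h)}y\,\hat g=hY+\pi h\log\frac s{\eps_*}.
$$
Outside the core, \eqref{split} gives
$$
\hat g=g_h+\tilde\jmath\cdot\nabla(\theta_h-\theta)+\frac12|\nabla(\theta_h-\theta)|^2,
\qquad|\nabla(\theta_h-\theta)|=\frac{|h|}{r|y-h|}.
$$
The first two terms contribute $O(Z+|h|\sqrt{\Lambda Z})$ to $S_1$. The third is symmetric about $h/2$. If $|h|\ge2s$, its integral over $\R^2\setminus(B_s(0)\cup B_s(h))$ is $2\pi\log(|h|/s)+O(s/|h|)$. So it contributes
$$
\pi h\log\frac{|h|}s+O(|h|^2+s),
$$
and this is trivially true also for $|h|<2s$. The three logarithms cancel, and we are left with
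$$
|S_1|\le C\big(|Y|+Z+\Lambda|h|^2+\eps^c\big).
$$
Together with \eqref{core}, \eqref{hbound} and \eqref{S0}, this proves \eqref{static}.
\end{proof}

\subsection{The modulated stress-energy tensor}

Let $u=u_\eps$ be well prepared. Set $Du:=\dd u-iu\,\dd\varphi$ and
$$
\tilde e:=\frac12|Du|^2+\frac{W(u)}{\eps^2},
$$
where the norm is the euclidean one in an orthonormal frame containing $\nn$. In each tube we write $u=e^{i\psi}v$. Then $\tilde e=\frac12|D_\nn u|^2+g_0$ for $r\le R$, with $g_0$ computed from $v(\tau,\cdot)$. The distance of $u$ from the point vortex solution is measured by
$$
\cC(\vartheta):=\int_{\Sigma_\vartheta}|D_\nn u|^2+\min\{1,r^2/R^2\}\,\tilde e,
$$
where the minimum is $1$ outside the tubes.

\begin{Proposition}\label{prostab}
If $\nu$ and then $p$ are small enough, for all $|\vartheta|\le3/2$ we have
$$
\cC(\vartheta)\le\eps^c,\qquad\int_{B_R}g(v)=\pi\log\frac R\eps+O(1)\quad\text{in both tubes.}
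$$
\end{Proposition}

\begin{proof}
By continuity it is enough to prove this assuming that, up to time $\vartheta$,
\begin{equation}\label{boot2}
\cC\le\Lambda^{-2},\qquad\int_{B_R}g(v)\le4\log(R/\eps).
\end{equation}
Since $\dm\ge\eps^{Cp^2}$, for small $p$ a negligible quantity remains so after multiplication by $(\Lambda/\dm)^C$.

{\it Step 1: consequences of \eqref{boot2}.}
On each slice $\|1-|u|^2\|_{L^2}\le C\eps\sqrt\Lambda$. By Sobolev's inequality and interpolation, $1-|u|^2$ is negligible in $L^3$ of the tubes. Hence
\begin{equation}\label{negl}
\int_{r\le2R}\big|1-|u|^2\big|\,r^{-5/4}\quad\text{is negligible.}
\end{equation}
Moreover
\begin{equation}\label{nozero}
|u|\ge1/2\qquad\text{outside the discs }\{r<R/8\}.
\end{equation}
This is the logarithmic argument of \cite{BG}. If $|u|<\frac12$ at a point, by \eqref{holder} we have $|u|<\frac34$ on a disc whose radius is a power of $\eps$. The concentric disc of radius $\eps$ then satisfies $\int|\nabla|u||^2+W/\eps^2\ge c'/\Lambda$, with $c'>0$ independent of $\eps$. As $|\nabla|u||\le|Du|$, this contradicts \eqref{boot2}.

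{\it Step 2: the functional.}
For one-forms $A,B$ let $[A,B]:=A\otimes B+B\otimes A-\langle A,B\rangle\eta$, and define
$$
\hat T:=\Lambda T_\eps-[j,\dd\varphi]+\tfrac12[\dd\varphi,\dd\varphi].
$$
This is the stress-energy tensor built from $Du$ in place of $\dd u$, plus the term $\frac12(1-|u|^2)[\dd\varphi,\dd\varphi]$. Since $T_\eps$, $j$ and $\dd\varphi$ are divergence free, off the two curves
\begin{equation}\label{divT}
\partial^\alpha\hat T_{\alpha\beta}=-\partial^\alpha\varphi\;\omega_{\alpha\beta}.
\end{equation}
Let $\varpi:=1+Kr^2/R^2$, with a large absolute constant $K$. Let $X:=w\,\nn$, where $w:=1+\zeta_0(r/2R)(N\varpi-1)$ in the tubes and $w:=1$ elsewhere. Thus $X=\varpi\,\partial_\tau$ for $r\le R$, $X=\partial_t$ outside the tubes, and $|\partial X|\le CK/d$. We set
$$
\cE(\vartheta):=\int^{\rm ren}_{\Sigma_\vartheta}\hat T(\nn,X)-\sum\Big(\int\zeta\,G\,\omega_{12}\,\dd y+\pi\log\frac1{\eps_*}\Big).
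$$
Here and below, sums and renormalizations run over the two vortices.

For $r\le R$ we have
\begin{align*}
\hat T(\nn,\nn)&=\tfrac12|D_\nn u|^2+\hat g+\tfrac12(1-|u|^2)\big(|\dd\varphi|^2-r^{-2}\big),\\
\omega_{12}&={\rm curl}\,j(v)+{\rm curl}\big((|u|^2-1)\nabla\psi\big).
\end{align*}
By Lemma \ref{lemnear} and \eqref{negl}, the last term in each line gives a negligible contribution, here and in Step 3. Hence $\cE$ equals, up to a negligible error,
\begin{equation}\label{Edec}
\sum(S_0+a\cdot S_1)+\int_{\Sigma_\vartheta}\big(w\tilde e-\zeta Ng_0\big).
\end{equation}
Since $w-\zeta N\ge NKr^2/R^2$ for $r\le R$, the integral is at least $c\,\cC+\frac K4\sum S_2$. Also $|a|R\le C/\Lambda$. If $K$ is large, Lemma \ref{lemstatic} therefore yields
\begin{equation}\label{coercive}
\cC+\sum\Big(|S_0|+\frac{|S_1|}R\Big)\le C(\cE+\eps^c).
\end{equation}

For $u_*$, the quantities $S_0$ and $\cC$ are negligible by the definition of $\eps_*$ and the decay of $1-f$, and $S_1=0$ by symmetry. A perturbation of size $\eps^2$ in $H^1\times L^2$ changes them by a negligible amount (for $S_0$ use \eqref{S0parts}). So \eqref{boot2} holds initially, and $\cE(-3/2)$ is negligible.

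{\it Step 3: evolution.}
We apply the divergence theorem to $\hat T^{\alpha\beta}X_\beta$ between two slices, after removing the tubes $\{r<\delta\}$. On their boundary $\partial_r\varphi=\partial_r\psi$ and $\partial_\tau\varphi=\partial_\tau\psi$, so the flux is $O(\delta|\log\delta|)$ for fixed $\eps$. There is no contribution from infinity, where $u-e^{i\varphi}$ stays in $H^1\times L^2$ and \eqref{crude} holds. By \eqref{divT}, the increment of the first term of $\cE$ is
$$
\iint-\hat T^{\alpha\beta}\partial_\alpha X_\beta+\partial^\alpha\varphi\,X^\beta\omega_{\alpha\beta}.
$$
For $r\le R$, the first integrand times the volume element $N\,\dd\tau\,\dd y$ is
$$
\Big(\partial_\tau(N\varpi)\,\hat T(\nn,\nn)-N^2\,\partial_i\varpi\;\hat T(\nn,e_i)\Big)\dd\tau\,\dd y .
$$
Here $\partial_\tau(N\varpi)=\zeta\,\dot a\cdot y+O(r^2/d^3)$ and $|\nabla\varpi|\le Cr/d^2$. Up to a term covered by \eqref{negl}, $|\hat T(\nn,e_i)|\le|D_\nn u||D_iu|$. For $r\ge R$ we simply use $|\partial X|\le C/d$. So the first integrand contributes, per unit of $\tau$,
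\begin{equation}\label{bulk}
\sum\dot a\cdot\int\zeta\,y\,\hat g+O(\cC/d+\eps^c).
\end{equation}

On the other hand, $\dd\omega=0$ gives
$$
\frac{\dd}{\dd\tau}\int\zeta G\,\omega_{12}=\int\partial_\tau(\zeta G)\,\omega_{12}+\big(\nabla^\perp(\zeta G)\big)_i\,\omega_{i\tau}.
$$
The term containing $\zeta\,\partial_\tau G=\frac12\zeta\,(\dot a\cdot y)\log(r/\eps_*)$ combines with \eqref{bulk} into $\dot a\cdot S_1$. The remaining terms containing $\omega$ can be written as $\iint\cR\wedge\omega$, for a one-form $\cR$ independent of $u$. Thus
\begin{equation}\label{evol}
\cE(\vartheta)\le\int\Big(\sum\dot a\cdot S_1+\frac Cd\,\cC\Big)\dd\tau+\iint\cR\wedge\omega+\eps^c .
\end{equation}
For $r\le R/2$ we have $\cR\wedge\omega=k_i\,\omega_{i\tau}\,\dd\tau\,\dd y$, where by \eqref{near}
$$
k:=\varpi N\nabla\varphi-\nabla^\perp G=O\Big(\frac{r+\rho}{d^2}\Big).
$$
We split $\cR$ into three pieces by smooth cutoffs in $r$.

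In $\{r\le2\rho\}$ we use $\int|\omega|\le C\int|\partial u|^2\le C\Lambda$. This piece is $O(\rho\Lambda/\dm^2)$, hence negligible.

In $\{\rho\le r\le R/2\}$ we use
$$
\omega_{\alpha\beta}=2(iD_\alpha u,D_\beta u)+\dd\big((|u|^2-1)\,\dd\varphi\big)_{\alpha\beta}.
$$
The first term contributes at most $Cd^{-2}\int r|D_\nn u||Du|\le C\cC/d$ per unit of $\tau$. We integrate the second by parts in space-time. By \eqref{crude} the result, boundary terms included, is $O(\eps\Lambda^C(\rho\,\dm)^{-C})$. This is negligible if $\nu$ is small.

Outside $\{r<R/4\}$, \eqref{nozero} gives $\omega=\dd\big((1-|u|^{-2})j\big)$, and
$$
\big|(1-|u|^{-2})j\big|\le C\big|1-|u|^2\big|\,\big(|Du|+|\dd\varphi|\big).
$$
Integrating by parts and using \eqref{crude}, this piece is negligible as well.

{\it Step 4: conclusion.}
Since $|\dot a|\le C/d^2$, from \eqref{evol} and \eqref{coercive} we get
$$
\cE(\vartheta)+\eps^c\le C\eps^c+C\int(\cE+\eps^c)\,\frac{\dd\tau}d .
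$$
By Gronwall's lemma and \eqref{total}, $\cE\le C\eps^{c-Cp}$, which is negligible for small $p$. The claim now follows from \eqref{coercive} and \eqref{staticbis}, and it improves \eqref{boot2}.
\end{proof}

\subsection{Main result}

For a future directed vector $P$, let $T^\pm_P$ be the tensor valued measures
$$
T^\pm_P:=P\otimes P\int_0^\infty\delta_{\pm\tau P}\,\dd\tau .
$$
If $P\in\HH$, they are the stress-energy tensors of a unit mass leaving the origin, or arriving there. If $P$ is null, $T^+_P$ describes a light ray.

\begin{Theorem}\label{teomain}
There is $p_0>0$ such that the following holds for $0<p\le p_0$.
\begin{itemize}
\item[(i)] Let $u_\eps$ be well-prepared solutions of \eqref{eqhyp} with impact parameters $b_\eps\to0$. Then along a subsequence, as measures in $(-1,1)\times\R^2$,
\begin{equation}\label{limit}
T_\eps\rightharpoonup\pi\big(T^-_Q+T^-_{\bar Q}\big)+\pi\big(T^+_{P_+}+T^+_{\bar P_+}\big)+\int T^+_L\,\dd\mu(L).
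\end{equation}
Here $P_+$ belongs to the scattering curve $\cS_p$, and $\mu$ is a nonnegative measure on the circle of null vectors $\{1\}\times S^1$, with total mass $2\pi(\gamma_0-P_+^0)$. The lagrangians $\ell_\eps$ converge to $\pi$ times the proper time on the four time-like half-lines.
\item[(ii)] For every $P_+\in\cS_p$ there is a sequence as in (i) for which \eqref{limit} holds with this $P_+$.
\end{itemize}
\end{Theorem}

All these sequences have the same limit for $t<0$, namely two disjoint straight lines of multiplicity one with no excess energy. By \eqref{loss}, $\mu\ne0$ unless $P_+\in\{Q,\bar Q\}$. When $\mu\ne0$, the limit energy is not absolutely continuous with respect to $\ell$. Moreover the rectifiable varifold carried by $\ell$ is not stationary at the origin, because $P_++\bar P_+\ne Q+\bar Q$.

\begin{proof}
Take a subsequence as in Proposition \ref{proscat} (i), and let $\Gamma$ be the union of the four limiting half-lines. By the local energy inequality, $e_\eps(t,\cdot)$ is bounded in $L^1_{\rm loc}$, uniformly in $t$. So we may assume that $T_\eps\rightharpoonup T$, where $T$ is symmetric, divergence free, and gives no mass to $\{t=0\}$.

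Let $x$ lie neither on $\Gamma$ nor on the cone $\{t=|\hat x|\}$. Its past light cone meets $\Gamma$ away from the origin. By \eqref{field} and \eqref{bounds}, $\dd\varphi$ is bounded near $x$ uniformly in $\eps$. By Proposition \ref{prostab}, $e_\eps\to0$ in $L^1$ near $x$. Hence $T$ is supported on the union of $\Gamma$ and the cone.

If a divergence free tensor is locally supported on $\{\phi=0\}$, testing with multiples of $\phi$ shows that $T^{\alpha\beta}\partial_\beta\phi=0$. So along a half-line with direction $P$ we have $T=T(P,P)\,P\otimes P$. There $R$ is bounded below and $\partial\psi$ is bounded in $L^2$. Proposition \ref{prostab} then shows that both $T_\eps(\nn,\nn)$ and $\ell_\eps$ have integral $\pi+o(1)$ on each disc $\{r\le R\}$. This identifies $T$ and the limit of $\ell_\eps$ on $\Gamma$.

Near the cone, and away from its vertex, the same remark gives $T(L,\cdot)=0$, where $L=(1,\hat x/|\hat x|)$. Now
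$$
\Lambda\,T_\eps(L,\partial_t)=\frac12|\partial_Lu|^2+\frac12\Big|\frac{\hat x^\perp}{|\hat x|}\cdot\nabla u\Big|^2+\frac{W(u)}{\eps^2}.
$$
So each of these terms is $o(\Lambda)$ in $L^1_{\rm loc}$. By the Cauchy--Schwarz inequality, $\ell_\eps$ and $T_\eps-e_\eps L\otimes L$ tend to zero there. Being divergence free, $T$ is constant along the generators of the cone, that is, of the form $\int T_L^+\dd\mu$. The mass of $\mu$ is given by the conservation of energy across $t=0$. This proves (i).

Statement (ii) follows from Proposition \ref{proscat} (ii), since $P_+=Q$ and $P_+=\bar Q$ give the same tensor.
\end{proof}

\begin{Remark}\label{remdim}\rm
The data can be modified for $|\hat x|\ge10$, by inserting two vortices of degree $-1$, so that they are constant outside a fixed disc. This does not affect the collision, and the new solutions satisfy the bound $\sup_\eps\int e_\eps\,\dd\hat x<\infty$ assumed in \cite{BNO}.

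Adding variables $x'\in\R^{n-2}$ on which nothing depends, Theorem \ref{teomain} describes the collision of two parallel flat defects of codimension two in any dimension. For $n=3,4$ the energy can again be made finite. Indeed, one evaluates the modified data, at $t=-1$, at the point $\hat x/\beta(x')$, where $\beta$ is a cutoff function equal to $1$ on a large ball. By Lorentz invariance, the result applies to any two intersecting time-like lines with small relative speed.
\end{Remark}

The smallness of $p$ is used in an essential way in the last step of Proposition \ref{prostab}, where the amplification $\eps^{-Cp}$ must be beaten by the accuracy $\eps^c$. Formula \eqref{incoming} predicts that two vortices of equal degree stay at a distance much larger than $\eps$ at every speed. We therefore expect \eqref{ode} to govern their collision for all $p$, but we have not proved this. Collisions of opposite degrees, the transversal crossing of two strings, and singularities of scalar interfaces all involve the scale $\eps$, and are outside the reach of the present method.

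\end{document}
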